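# Higher gerbes, and fields with a smooth action of an infinite symmetric group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a field of characteristic $0$ and $\mathfrak S_\Psi$ the symmetric group of an infinite set $\Psi$. We classify the extensions $K|k$ with a smooth $\mathfrak S_\Psi$-action that are generated by finitely many orbits. Their category is anti-equivalent to a category of free systems of higher algebraic gerbes, each built in finitely many steps. In particular, $K$ determines algebraic groups $\pi_1,\pi_2,\dots$. For the field of invariants of a group $H$ acting faithfully on $Y^\Psi$ one has $\pi_1=H$ and the other groups vanish, but in general every higher gerbe occurs. We deduce a form of Hilbert's Theorem 90 and of Schur–Weyl duality that holds for all such $K$ and in all cohomological degrees.

## 1. Introduction

### 1.1. Motivation and goals

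An action of $\mathfrak S_\Psi$ is *smooth* if each element is fixed by the pointwise stabilizer $\mathfrak S_{\Psi|I}$ of some finite $I\subset\Psi$. For a field $K$ with a smooth action, let $\mathrm{Sm}_K(\mathfrak S_\Psi)$ be the category of smooth $K$-semilinear representations. Rovinsky [R1, R3] and Nagpal–Snowden [NS] studied what remains of Hilbert's Theorem 90 in these categories.

The answer depends on $K$. Over the function field of a power $Y^\Psi$ of a variety, all finite-dimensional objects are trivial. In [R3] Rovinsky treats the fields $k(Y^\Psi)^H$ for tori and for several subgroups $H$ of $\mathrm{PGL}_2$. He finds that the simple finite-dimensional objects match the irreducible representations of $H$, and asks for a general relation of Schur–Weyl type. He also asks for a description of the coefficient fields themselves. Invariant subfields of $k(Y^\Psi)$ are described in [R2] when $Y$ is a curve.

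An arbitrary $K$ comes with neither $Y$ nor $H$, and our goal is to find what replaces them. The model is the field of cross-ratios, which is the union of the function fields of the moduli spaces $M_{0,I}$. The stacks $[(\mathbb P^1)^I/\mathrm{PGL}_2]$ continue this sequence to $\#I<3$, and they are the fibre powers of a single morphism. We show that every finitely generated $K$ has a unique continuation of a similar kind, provided higher stacks are allowed, and that it governs $\mathrm{Sm}_K(\mathfrak S_\Psi)$.

### 1.2. Basic notation

Throughout, $\operatorname{char}k=0$. An *$\mathfrak S_\Psi$-field* is an extension $K|k$ with a smooth $k$-linear action. Put $K_I=K^{\mathfrak S_{\Psi|I}}$ and $[n]=\{1,\dots,n\}$. We regard $I\mapsto K_I$ as a functor on the category $\mathrm{FI}$ of finite sets and injections, and use the same notation for representations. The field $K$ is *finitely generated* if it is generated over $k$ by finitely many orbits. It is *generated in width $\le d$* if these orbits can be chosen to meet $K_I$ for a set $I$ with $d$ elements.

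Stacks are higher stacks (§2), and limits are homotopy limits. A *gerbe* is a stack $\mathcal Y$ with exactly one point. By Proposition 2.2, this means that $\pi_0\mathcal Y$ is the spectrum of a finitely generated field $\kappa(\mathcal Y)$, and that the $\pi_n\mathcal Y$ are algebraic groups, almost all trivial. They need not be affine or connected. An irreducible stack $\mathcal Z$ has a gerbe $\mathcal Z^\circ\subseteq\mathcal Z$ at its generic point.

**Definition 1.1.** A *system* is a contravariant functor $I\mapsto\mathcal X_I$ from $\mathrm{FI}$ to the sheaves of §2. Its matching objects are $M_I=\lim_{J\subsetneq I}\mathcal X_J$, with $M_\varnothing=\operatorname{Spec}k$. A system is

- *free* if each $\mathcal X_I$ is a gerbe, each $M_I$ is an irreducible stack, and $\mathcal X_I$ maps to $M_I^\circ$;
- *of width $\le d$* if moreover $\mathcal X_I\simeq M_I^\circ$ for $\#I>d$;
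- *faithful* if $\mathcal X_I$ is the spectrum of a field for all large $I$.

### 1.3. Results

**Theorem 1.2 (Classification).** *The functor*
$$\mathcal X\longmapsto K=\varinjlim_{I\subset\Psi}\kappa(\mathcal X_I)$$
*is an anti-equivalence from the $\infty$-category of faithful free systems of finite width to the category of finitely generated $\mathfrak S_\Psi$-fields. One has $K_I=\kappa(\mathcal X_I)$ for all $I$. If $K$ is generated in width $\le d$, then $\mathcal X$ has width $\le d$.*

A free system is built one cardinality at a time. Its values on sets with fewer than $n$ elements determine $M_{[n]}$. The value on $[n]$ then amounts to a morphism of gerbes
$$\mathcal Y_n\longrightarrow[M_{[n]}^\circ/\mathfrak S_n],\qquad \mathcal Y_n=[\mathcal X_{[n]}/\mathfrak S_n].\tag{1.1}$$
So $K$ is the same thing as a finite sequence $\mathcal Y_0,\dots,\mathcal Y_d$ of such data, subject to faithfulness and to the irreducibility of all $M_I$. The last condition is automatic if the morphisms (1.1) have geometrically irreducible fibres (§6). The field $k(Y^\Psi)^H$ corresponds to $\mathcal Y_0=BH$ and $\mathcal Y_1=[Y/H]^\circ$.

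We call the groups $\pi_n\mathcal X_\varnothing$ the *higher Galois groups* of $K$.

**Theorem 1.3 (Higher Galois groups).** *Let $K$ correspond to a system $\mathcal X$ of width $\le d$.*

1. *$\pi_n\mathcal X_I$ is trivial for all $I$ and all $n>d$.*
2. *There is a polynomial $p$ of degree $\le d$ such that, for every finite set $I$,*
$$p(\#I)=\operatorname{tr.deg}(K_I|k)+\sum_{n\ge1}(-1)^n\dim\pi_n\mathcal X_I.$$
3. *Every gerbe occurs as $\mathcal X_\varnothing$ for some finitely generated $K$.*

For $I\subset\Psi$ and a vector bundle $E$ on $\mathcal X_I$, put
$$E_K=\varinjlim_{J\supseteq I}\Gamma(\mathcal X_J,E),\qquad P(I,E)=K\langle\mathfrak S_\Psi\rangle\otimes_{K\langle\mathfrak S_{\Psi|I}\rangle}E_K,$$
where $K\langle G\rangle$ is the skew group ring.

**Theorem 1.4 (Hilbert's Theorem 90 and Schur–Weyl duality).** *Let $K$ be finitely generated, with system $\mathcal X$.*

1. *The functor $E\mapsto E_K$ is an equivalence from vector bundles on $\mathcal X_I$ to finite-dimensional objects of $\mathrm{Sm}_K(\mathfrak S_{\Psi|I})$.*
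2. *For all $q\ge0$,*
$$\operatorname{Ext}^q_{\mathrm{Sm}_K(\mathfrak S_\Psi)}\bigl(P(J,E'),P(I,E)\bigr)\cong\bigoplus_{f\colon I\hookrightarrow J}H^q(\mathcal X_J,E'^\vee\otimes f^*E).$$
3. *If the action on $K$ is non-trivial, every finitely generated object lies in the thick subcategory of the derived category generated by the $P(I,E)$.*

In particular, if $\mathcal X_\varnothing$ has a point over $K^{\mathfrak S_\Psi}$, the finite-dimensional semilinear representations are the algebraic representations of $\pi_1$. The higher groups appear in the Ext groups.

For instance, let $K=k(x_{uv}+x_{vw}+x_{wu}\mid u,v,w\in\Psi)$, where the $x_{uv}=-x_{vu}$ are indeterminates. Then $\mathcal X_\varnothing=B^2\mathbb G_{\mathrm a}$. All finite-dimensional objects are trivial, yet $\operatorname{Ext}^*(K,K)=k[t]$ with $\deg t=2$ (Example 8.2). Over $k(\Psi)$, by contrast, finitely generated objects have finite injective dimension [NS].

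**Remarks 1.5.**

1. Theorem 1.2 is an algebraic counterpart of the Aldous–Hoover theorem [Al], which builds an exchangeable array from independent variables attached to finite sets of indices. Here these variables live on stacks, and they are unique.
2. Hrushovski [Hr] and Goodrick–Kim–Kolesnikov [GKK] relate failures of amalgamation in stable theories to groupoids and polygroupoids; see also Kamensky [Ka]. The recovery of a group from generic data goes back to Weil. The presentation of higher stacks by simplicial schemes is developed in [Pr].
3. Proposition 4.2 follows the pattern of the shift theorems in [R3, NS, BDES, DEF]. For linear representations, the derived category was described by Sam–Snowden [SS].

## 2. Stacks, generic points and gerbes

Let $\mathcal S$ be the category of spectra of localizations of finitely generated $k$-algebras. A morphism in $\mathcal S$ is *smooth* if it is flat with geometrically regular fibres. Finite type is not required, so every extension of finitely generated fields is smooth. Finite jointly surjective families of smooth morphisms define a subcanonical topology.

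Let $\mathcal T$ be the $\infty$-topos of hypercomplete sheaves of spaces on $\mathcal S$. "Epimorphism" means effective epimorphism. We use three general facts.

- Colimits in $\mathcal T$ commute with base change.
- A cartesian transformation of diagrams stays cartesian when the colimits are adjoined ("descent", [L1, 6.1.3.9]).
- $\mathcal T$ has enough points [L2, A.4.0.5], so equivalences can be tested on stalks.

Following [Si] and [TV, §1.3], call a morphism $\mathcal Y\to\mathcal Z$ *$0$-smooth* if its base changes to objects of $\mathcal S$ are smooth morphisms in $\mathcal S$. Call it *$n$-smooth* if for each $S\to\mathcal Z$ with $S\in\mathcal S$, after replacing $S$ by a cover, there is an $(n-1)$-smooth epimorphism $U\to\mathcal Y\times_{\mathcal Z}S$ with $U\to S$ $0$-smooth. It is *smooth* if it is $n$-smooth for some $n$. A *stack* is an object smooth over $\operatorname{Spec}k$. Thus a stack has an *atlas*: a smooth epimorphism from a regular scheme in $\mathcal S$.

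The usual inductions on $n$ show that smoothness is stable under composition and base change, and has its original meaning in $\mathcal S$. It can be tested after base change along an epimorphism, or after precomposition with a smooth epimorphism. Stacks are truncated. The rank of $\Omega^1$ extends to a relative dimension of smooth morphisms, which is additive and stable under base change.

A *point* of $\mathcal Y$ is a morphism $\operatorname{Spec}L\to\mathcal Y$, with $L|k$ finitely generated, up to extension of $L$. It is *generic* if this morphism is smooth. A stack is *irreducible* if it has exactly one generic point. A morphism is *dense* if it is smooth and its image contains all generic points of the target.

**Lemma 2.1.**

1. *A smooth morphism that is surjective on points is an epimorphism.*
2. *A non-empty stack has a generic point. A smooth morphism preserves generic points, and a generic point in its image lifts to a generic point.*
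3. *Dense morphisms are stable under composition and under base change along smooth morphisms.*
4. *A stack is a finite coproduct of irreducible stacks. The image of a generic point of a stack is a gerbe, and its inclusion is smooth.*
5. *Every morphism from a stack to a gerbe is smooth.*

*Proof.* (1) The morphisms $U\to S$ in the definition are then covers.

(2) The generic points of an atlas give generic points, and smooth morphisms compose. To lift a generic point, take a generic point of the fibre over it. Part (3) follows from (2).

(4) If two components of an atlas have non-empty fibre product over the stack, their generic points have the same image by (2). Grouping the components by this image gives the decomposition. A generic point $\operatorname{Spec}L\to\mathcal Y$ maps to its image by a smooth epimorphism, which gives the second claim.

(5) A gerbe is covered by some $\operatorname{Spec}L$, and a regular scheme in $\mathcal S$ over $L$ is smooth over $L$. ∎

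**Proposition 2.2.** *An object $\mathcal Y$ is a gerbe if and only if it is truncated, $\pi_0\mathcal Y=\operatorname{Spec}\kappa$ for a finitely generated field $\kappa$, and for some $y\colon\operatorname{Spec}L\to\mathcal Y$ all $\pi_n(\mathcal Y,y)$ are algebraic groups over $L$. In that case*
$$\dim\mathcal Y=\operatorname{tr.deg}(\kappa|k)+\sum_{n\ge1}(-1)^n\dim\pi_n\mathcal Y.$$

*Proof.* Under these conditions the $n$-th step of the Postnikov tower is locally $B^n\pi_n$, which is smooth of dimension $(-1)^n\dim\pi_n$. This gives sufficiency and the formula. Now let $\mathcal Y$ be a gerbe and $y$ an $L$-point.

*The sheaf $\pi_0$.* Let $V$ be an atlas of the groupoid $R=\operatorname{Spec}L\times_{\mathcal Y}\operatorname{Spec}L$. The kernel of $L\otimes_kL\to\mathcal O(V)$ is a coideal. By Sweedler's theorem [Sw], every coideal of $L\otimes_kL$ is the kernel of the map to $L\otimes_\kappa L$ for an intermediate field $\kappa$. Hence the image $\bar R$ of $R$ is an equivalence relation inside $\operatorname{Spec}(L\otimes_\kappa L)$ that contains its generic points.

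Let $(a,b)$ be an $S$-point of $\operatorname{Spec}(L\otimes_\kappa L)$. Consider the locus of $c$ in $S\times_\kappa\operatorname{Spec}L$ where $(a,c)$ and $(c,b)$ both land in the generic points. It is a localization containing the generic points of every fibre over $S$, so it covers $S$. By transitivity $(a,b)\in\bar R$. Therefore $\pi_0\mathcal Y=\operatorname{Spec}\kappa$.

*The sheaf $\pi_1$.* After base change we may assume $\kappa=L$. The loop object $\Omega=\Omega_y\mathcal Y$ is then a stack. Let $\Omega_1,\dots,\Omega_r$ be the gerbes at its generic points. Put $G=\pi_0\Omega$ and $Y=\coprod\pi_0\Omega_i\subseteq G$. By the first step, $Y$ is a finite union of spectra of fields.

The shear automorphisms $(a,b)\mapsto(a,ab)$ and $(a,b)\mapsto(ab,b)$ of $\Omega\times_L\Omega$ permute its generic points. So multiplication is a birational group law on a smooth model of $Y$. By Weil's theorem [BLR, 5.1, Theorem 5], $Y$ is the scheme of generic points of an algebraic group $H$ that induces this law.

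Let $g$ be a section of one of the groups $G,H$ over $S$. Translations preserve the generic points of fibres. Hence, over a cover of $S$, there is $c\in Y$ with $gc\in Y$. Send $g$ to $(gc)\cdot c^{-1}$, with this last product computed in the other group.

The result does not change when $c$ is replaced by $ce$, if $(c,e)$ and $(gc,e)$ land in the generic points of $Y\times_LY$. Any two choices of $c$ locally have a common replacement of this form, so the map is well defined. Choosing $c$ with $c,hc,ghc\in Y$ shows that it is a homomorphism. The two homomorphisms so obtained are mutually inverse, so $G\cong H$.

*The higher sheaves.* After enlarging $L$, a translation identifies $\pi_n(\mathcal Y,y)=\pi_{n-1}(\Omega,1)$ with $\pi_{n-1}$ of the gerbe $\Omega_1$. Induction on $n$ finishes the proof. ∎

## 3. Complexes and free systems

A *complex* is a finite poset with a least element in which every lower interval is Boolean. Its elements are *faces*, and each face $\sigma$ has a vertex set $V(\sigma)$. Distinct faces may have the same vertices. A *subcomplex* is a non-empty lower set. The *join* $\Theta*\Sigma$ is the product poset. We write $\Delta^I$ for the poset of subsets of $I$, and $\partial\Delta^I$ for the poset of proper subsets.

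For a system $Z$ put $Z(\Sigma)=\lim_{\sigma\in\Sigma}Z_{V(\sigma)}$. This turns unions of subcomplexes into fibre products. The symbols $\operatorname{colim}_T$ and $\operatorname{colim}_U$ always denote colimits over the non-empty finite subsets of $\mathbb N$, ordered by reverse inclusion.

**Lemma 3.1.** *Let $Z$ be a system, $\Theta$ a complex and $m\ge1$. Suppose that $Z(\Theta*\Sigma*\Delta^{[m]})\to Z(\Theta*\Sigma)$ is an epimorphism for every complex $\Sigma$. Then*
$$\operatorname{colim}_TZ(\Theta*\Delta^{T\times[m]})\simeq Z(\Theta).$$

*Proof.* Put $W_T=Z(\Theta*\Delta^{T\times[m]})$. Then $W(\Sigma)=Z(\Theta*\Sigma')$, where $\Sigma'$ is glued from the simplices $\Delta^{V(\sigma)\times[m]}$, $\sigma\in\Sigma$. So $W(\Sigma*\Delta^{[1]})\to W(\Sigma)$ is always an epimorphism.

Pass to a stalk, and represent $W$ on the finite subsets of $\mathbb N$ by a Reedy fibrant diagram of simplicial sets. The maps just mentioned become Kan fibrations that are surjective on $\pi_0$. They are therefore surjective on $q$-simplices for every $q$.

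Fix a $q$-simplex $z$ of $W_\varnothing$. Let $Q$ be the poset of pairs $(T,x)$, where $x$ is a $q$-simplex of $W_T$ over $z$. A finite subcomplex $\Sigma\subset Q$ defines a $q$-simplex of $W(\Sigma)$. Choose $c\in\mathbb N$ not occurring in $\Sigma$, and lift this simplex to $W(\Sigma*\Delta^{\{c\}})$. This extends the inclusion of $\Sigma$ to a map from its cone into $Q$.

Hence $Q$ minus its least element is weakly contractible. In other words, $\operatorname{hocolim}_T(W_T)_q\to(W_\varnothing)_q$ is a weak equivalence for each $q$. Taking diagonals proves the lemma. ∎

**Lemma 3.2.** *Let $\mathcal X$ be a system of gerbes in which all matching maps $\mathcal X_I\to M_I$ are dense. Let $\Sigma_0\subseteq\Sigma$ be complexes and $m\ge1$.*

1. *$\mathcal X(\Sigma)\to\mathcal X(\Sigma_0)$ is dense.*
2. *Fix $\xi\colon\operatorname{Spec}L\to\mathcal X(\Sigma)$. Let $\Phi(\Sigma_0)$ be the fibre of $\mathcal X(\Sigma_0*\Delta^{[m]})\to\mathcal X(\Sigma_0)$ over the image of $\xi$. Then $\Phi(\Sigma_0)$ is a non-empty stack, and $\Phi(\Sigma)\to\Phi(\Sigma_0)$ is dense.*
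3. *$\operatorname{colim}_T\mathcal X(\Sigma*\Delta^{T\times[m]})\simeq\mathcal X(\Sigma)$.*

*Proof.* Consider a contravariant functor on the subcomplexes of $\Sigma$ that turns unions into fibre products. Suppose that it sends the inclusion $\partial\sigma\subset\sigma$ of the boundary of each non-empty face to a dense morphism. Attaching one face at a time shows that all inclusions go to smooth morphisms. Repeating the argument with Lemma 2.1(3) shows that they go to dense ones. This proves (1).

For (2), the map $\Phi(\sigma)\to\Phi(\partial\sigma)$ is obtained from the dense morphism
$$\mathcal X(\sigma*\Delta^{[m]})\to\mathcal X\bigl(\sigma\cup(\partial\sigma*\Delta^{[m]})\bigr)$$
by base change along $\operatorname{Spec}L\to\mathcal X(\sigma)$. The latter is smooth because $\mathcal X(\sigma)$ is a gerbe. So the first paragraph applies to $\Phi$. Also $\Phi(\Delta^\varnothing)$ is a fibre of a morphism of gerbes, hence a non-empty stack.

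Part (3) follows from (1), (2) and Lemmas 2.1(1) and 3.1. ∎

By part (1) and Lemma 2.1, the hypothesis of Lemma 3.2 is equivalent to freeness. A free system has width $\le d$ exactly when its matching maps are monomorphisms for $\#I>d$. Both properties pass to the shifted systems $I\mapsto\mathcal X_{J\sqcup I}$.

## 4. Local structure of finitely generated $\mathfrak S_\Psi$-fields

The *ideal* of a finite set of elements over a field is the ideal of polynomial relations among them. Suppose that an $\mathfrak S_\Psi$-field $K$ is generated over $k$ by finite sets $b_S\subset K_S$, indexed by the finite $S\subset\Psi$, with $gb_S=b_{gS}$. For a lower set $\Sigma$ of finite subsets put $K[\Sigma]=k(b_S\mid S\in\Sigma)$.

The family $(b_S)$ is *free* if, for each $S\neq\varnothing$, the ideal of $b_S$ over $k(b_{S'}\mid S'\not\supseteq S)$ is defined over $K[\partial\Delta^S]$.

**Lemma 4.1.** *For a free family, $K_I=K[\Delta^I]$, and the system $X_I=\operatorname{Spec}K_I$ is free.*

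*Proof.* Adding one face at a time shows that $K[\Sigma]$ and $K[\Sigma']$ are linearly disjoint over $K[\Sigma\cap\Sigma']$. An element of $K_I$ lies in some $K[\Delta^J]$ with $J\supseteq I$. It then lies in a conjugate $K[\Delta^{J'}]$ with $J\cap J'=I$, and so in $K[\Delta^I]$.

By induction on the number of faces, $\mathcal O(X(\Sigma))$ is a domain with fraction field $K[\Sigma]$. Indeed, attaching a face $S$ gives
$$\mathcal O(X(\Sigma))\otimes_{\mathcal O(X(\partial\Delta^S))}K_S\subseteq K[\Sigma]\otimes_{K[\partial\Delta^S]}K_S\subseteq K.$$
So the matching maps are dense. ∎

**Proposition 4.2.** *Let $K$ be generated in width $\le d$. After removing a finite subset from $\Psi$ and restricting the action, $K$ has a free family of generators that is empty on sets with more than $d$ elements.*

*Proof.* We use induction on $d$, the case $d=0$ being trivial. Choose an equivariant generating family of finite sets $a_R\subset K_R$, indexed by the $d$-element subsets $R$.

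Let $\delta_R\supseteq k$ be the smallest field of definition of the ideal of $a_R$ over $k(a_{R'}\mid R'\ne R)$. It is generated by the coefficients of a reduced Gröbner basis. So it is finitely generated and is fixed pointwise by $\mathfrak S_{\Psi|R}$.

For one fixed $R$, the generators of $\delta_R$ involve finitely many $a_{R'}$ with $R'\ne R$. Let $J$ be the union of the corresponding sets $R'\smallsetminus R$. Then
$$\delta_R\subseteq B:=k(a_{R'}\mid R'\cap J\ne\varnothing).$$
By equivariance this holds for every $R$ disjoint from $J$. Consequently:

(∗) The ideal over $B$ of any collection of sets $a_R$ with $R\cap J=\varnothing$ is generated by the ideals of the individual $a_R$. The ideal of $a_R$ is defined over $\delta_R$.

The $\mathfrak S_{\Psi\smallsetminus J}$-field $B$ is generated in width $\le d-1$. By induction there is a cofinite $\Psi'\subseteq\Psi\smallsetminus J$ for which $B$ has a free family $(b_S)$, empty for $\#S\ge d$. Lemma 4.1 gives $\delta_R\subseteq B[\Delta^{R\cap\Psi'}]$.

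For $S\subset\Psi'$ let $a'_S$ be the union of the $a_R$ with $R\cap J=\varnothing$ and $R\cap\Psi'=S$. The sets $b_S\cup a'_S$ generate $K$, and we check that they form a free family. Fix $S\neq\varnothing$ and put $\Sigma=\{S'\mid S'\not\supseteq S\}$.

By (∗), $K[\Sigma]$ is linearly disjoint from $B$ over $B[\Sigma]$. So the ideal of $b_S$ over $K[\Sigma]$ is defined over $B[\partial\Delta^S]\subseteq K[\partial\Delta^S]$. Again by (∗), the ideal of $a'_S$ over $K[\Sigma](b_S)$ is defined over $B[\Delta^S]\subseteq K[\partial\Delta^S](b_S)$. Transitivity of linear disjointness completes the check. ∎

## 5. The system of gerbes of a field

Let $K$ be generated in width $\le d$, and put $X_I=\operatorname{Spec}K_I$. By §4 all $K_I$ are finitely generated, and there is $N\ge1$ such that

- the system $I\mapsto X_{[N]\sqcup I}$ is free;
- $K_{[N]\sqcup I}$ is generated by the subfields $K_{[N]\sqcup S}$ with $S\subseteq I$ and $\#S\le d$.

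Put $D=\Delta^{[N]}$ and $D^T=\Delta^{T\times[N]}$. A *cone* is a complex isomorphic to some $D*\Sigma$. An inclusion is *conical* if it is isomorphic to one of the form $D*\Sigma_0\subseteq D*\Sigma$. Lemma 3.2 applies to $X$ on cones and conical inclusions. Define
$$C(\Theta)=\operatorname{colim}_TX(\Theta*D^T),\qquad \mathcal X_I=C(\Delta^I).$$

### 5.1. Gluing

Lemma 3.2(3) gives
$$C(\Theta)\simeq X(\Theta)\quad\text{if $\Theta$ is a cone.}\tag{5.1}$$
For any two subcomplexes $\Theta_1,\Theta_2$ of a complex, restriction gives an equivalence
$$\operatorname{colim}_UC\bigl((\Theta_1*D^U)\cup\Theta_2\bigr)\simeq C(\Theta_1\cup\Theta_2).\tag{5.2}$$
To see this, exchange the two colimits. With $\Theta_0=\Theta_1\cap\Theta_2$, the term indexed by $(T,U)$ is
$$X(\Theta_1*D^T*D^U)\times_{X(\Theta_0*D^T)}X(\Theta_2*D^T).$$
Its colimit over $U$ is $X((\Theta_1\cup\Theta_2)*D^T)$, by (5.1) for the cone $\Theta_1*D^T$.

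In particular $\operatorname{colim}_UC(\Theta*D^U)\simeq C(\Theta)$. Each structure map of this colimit factors through a copy of $C(\Theta*D)$, so
$$X(\Theta*D)\simeq C(\Theta*D)\to C(\Theta)\quad\text{is an epimorphism.}\tag{5.3}$$

The main point is that $C$, although defined by a colimit, turns unions into fibre products.

**Lemma 5.1.** *If the inclusion $A=\Theta\cap A'\subseteq A'$ is conical, then $C(\Theta\cup A')\simeq C(\Theta)\times_{C(A)}C(A')$.*

*Proof.* Fix $U\ne\varnothing$, and put $B=\Theta*D^U$ and $\Xi=B\cup A'$. We claim that $C(\Xi)\simeq X(\Xi)$.

By Lemma 3.1 it suffices to show that $X(\Xi*\Sigma*D)\to X(\Xi*\Sigma)$ is an epimorphism for all $\Sigma$. Replacing $\Theta,A,A'$ by their joins with $\Sigma$, we need only treat $X(\Xi*D)\to X(\Xi)$.

The two inclusions
$$\Xi\subset(B*D)\cup A'\subseteq\Xi*D$$
are pushouts of the conical inclusions $B\subset B*D$ and $(A*D)\cup A'\subseteq A'*D$. So the morphism is smooth.

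Its fibre over a point is $\Phi(B)\times_{\Phi(A)}\Phi(A')$, where $\Phi(-)$ is the corresponding fibre of $X(-*D)\to X(-)$. The inclusions $A\subset A*D^U$, $A*D^U\subseteq B$ and $A\subseteq A'$ are conical. By Lemma 3.2(2), both $\Phi(B)$ and $\Phi(A')$ map densely to the non-empty stack $\Phi(A)$. So the fibre is non-empty, and the claim follows.

The claim and (5.1) give
$$C\bigl((\Theta*D^U)\cup A'\bigr)\simeq C(\Theta*D^U)\times_{C(A)}C(A').$$
Take the colimit over $U$ and apply (5.2). ∎

**Proposition 5.2.** *The natural map $C(\Theta)\to\mathcal X(\Theta)$ is an equivalence for every complex $\Theta$.*

*Proof.* This holds for simplices. So it suffices to show that
$$C(\Theta_1\cup\Theta_2)\to C(\Theta_1)\times_{C(\Theta_0)}C(\Theta_2),\qquad\Theta_0=\Theta_1\cap\Theta_2,\tag{5.4}$$
is always an equivalence. For $i=0,1$ consider the morphisms
$$g_{i,U}\colon C\bigl((\Theta_i*D^U)\cup\Theta_2\bigr)\to C(\Theta_i*D^U).$$
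For $i\le j$ and $\varnothing\ne U\subseteq U'$, the inclusion $\Theta_i*D^U\subseteq\Theta_j*D^{U'}$ is conical. By Lemma 5.1, $g_{j,U'}$ is a base change of $g_{i,U}$.

By (5.2), the colimit of the $g_{i,U}$ is $g_{i,\varnothing}\colon C(\Theta_i\cup\Theta_2)\to C(\Theta_i)$. By descent, each $g_{i,U}$ is a base change of $g_{i,\varnothing}$.

Hence both sides of (5.4) become the source of $g_{1,U}$ after base change along $C(\Theta_1*D^U)\to C(\Theta_1)$. For $\#U=1$ this is an epimorphism by (5.3). So (5.4) is an equivalence. ∎

### 5.2. Freeness

**Proposition 5.3.** *The system $\mathcal X$ is free of width $\le d$, and $\mathcal X_I\simeq X_I$ for $\#I\ge N$.*

*Proof.* The last assertion is (5.1). For $I\ne\varnothing$ write $\Delta=\Delta^I$ and $\partial=\partial\Delta^I$. Let $\mu_I\colon\mathcal X(\Delta)\to\mathcal X(\partial)$ be the matching map. We identify $C$ with $\mathcal X$ by Proposition 5.2.

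*Step 1: $\mu_I$ is a monomorphism if $\#I>d$.* For $T\ne\varnothing$, the field $K_{I\sqcup T\times[N]}$ is generated by the $K_{I'\sqcup T\times[N]}$ with $I'\subsetneq I$. So $X(\Delta*D^T)\to X(\partial*D^T)$ is a monomorphism.

Let $\Theta$ consist of two copies of $\Delta$ glued along $\partial$. Then $X(\Theta*D^T)\to X(\Delta*D^T)$ is an isomorphism. Taking the colimit over $T$ shows that the projection $\mathcal X_I\times_{M_I}\mathcal X_I\to\mathcal X_I$ is an equivalence, as required.

*Step 2: $\mu_I$ is smooth.* We use descending induction on $\#I$.

If $\#I>N+d$, write $\Delta=D*\Delta^{I'}$ and put $A=D*\partial\Delta^{I'}$. The faces of $\partial$ outside $A$ contain $I'$, so $\mathcal X(\partial)\to\mathcal X(A)$ is a monomorphism by Step 1. Hence $\mu_I$ is a base change of $\mathcal X(\Delta)\to\mathcal X(A)$. This is smooth because $A\subset\Delta$ is conical.

Now suppose that the matching maps of all larger sets are smooth. Put $\Lambda=\Delta\cup(\partial*D)$. By (5.3) it suffices to show that $\mathcal X(\Lambda)\to\mathcal X(\partial*D)$ is smooth. With $D'$ a second copy of $D$, consider the chains
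$$\Lambda\subset\Delta\cup(\partial*D*D')\subset\Lambda*D',\qquad \partial*D\subset\partial*D*D'\subset\Lambda*D'.$$

In the first chain, the first inclusion is a pushout of a conical one. The second adds only faces that strictly contain $I$. So $\mathcal X(\Lambda*D')\to\mathcal X(\Lambda)$ is smooth, and it is an epimorphism by (5.3).

In the second chain, the first inclusion is conical. The second is a pushout of the conical inclusion $\partial*D'\subset\Delta*D'$. So $\mathcal X(\Lambda*D')\to\mathcal X(\partial*D)$ is smooth. Therefore $\mathcal X(\Lambda)\to\mathcal X(\partial*D)$ is smooth.

*Step 3: conclusion.* All inclusions of complexes now give smooth morphisms. By (5.3), $X_{I\sqcup[N]}\to\mathcal X_I$ is a smooth epimorphism for every $I$, including $\varnothing$. So $\mathcal X_I$ is a gerbe.

A generic point of $\mathcal X(\partial)$ lifts to a generic point of $X(\partial*D)$. This in turn lifts to $X(\Delta*D)$, since that inclusion is conical. So $\mu_I$ is dense. ∎

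### 5.3. Proof of Theorem 1.2

Let $\mathcal X$ be any faithful free system of width $\le d$. Put $\kappa_I=\kappa(\mathcal X_I)=\mathcal O(\mathcal X_I)$ and $K=\varinjlim\kappa_I$.

An element of $\kappa_{I\sqcup[m]}$ fixed by $\mathfrak S_{\Psi|I}$ gives a compatible family of functions on the $\mathcal X_{I\sqcup T\times[m]}$. By Lemma 3.2(3) it lies in $\kappa_I$. Thus $K_I=\kappa_I$.

Choose $N\geq 1$ such that $\mathcal X_I$ is a scheme for $\#I\ge N$. For $\#I>d$, the map $\mathcal X(D*\Delta^I)\to\mathcal X(D*\partial\Delta^I)$ is a monomorphism from the spectrum of a field to an affine scheme. So $K_{[N]\sqcup I}$ is generated by the $K_{[N]\sqcup I'}$ with $I'\subsetneq I$. It follows that $K$ is generated by the conjugates of $K_{[N+d]}$, and is finitely generated.

Proposition 5.3 gives essential surjectivity and the bound on the width.

For full faithfulness, let $\rho$ be restriction to sets with at least $N$ elements. For a functor $Z$ on such sets put $(\theta Z)_I=\operatorname{colim}_TZ_{I\sqcup T\times[N]}$. There are natural transformations $\theta\rho\to\mathrm{id}$ and $\rho\theta\to\mathrm{id}$. By Lemma 3.2(3), they are equivalences on free systems and on their restrictions, respectively. So $\rho$ is fully faithful on free systems.

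Given two faithful systems, take $N$ so large that both restrictions consist of spectra of fields. Morphisms between the restrictions then form a set, namely the set of equivariant $k$-embeddings of the associated fields, in the opposite direction. ∎

## 6. Higher Galois groups

**Lemma 6.1.** *Let $Z$ be a system and $\#T=m\ge1$. Suppose that $Z_{T'}$ is $0$-truncated for all $\varnothing\ne T'\subsetneq T$. Then on stalks, at every base point,*
$$\pi_iZ(\partial\Delta^T)\cong\pi_{i+m-1}Z_\varnothing\qquad(i\ge1).$$

*Proof.* Map $Z(\partial\Delta^T)$ to the discrete limit over the non-empty proper subsets of $T$. A fibre is the space of extensions over the disc of a map $S^{m-2}\to Z_\varnothing$. If non-empty, it is equivalent to $\Omega^{m-1}Z_\varnothing$. ∎

*Proof of Theorem 1.3(1) and (2).* Put $Z_T=\mathcal X_{I\sqcup T\times[N]}$ with $N$ large, and take $\#T=d+1$. The map $Z_T\to Z(\partial\Delta^T)$ comes from attaching faces with more than $d$ vertices, so it is a monomorphism. Its source is a scheme that covers $Z_\varnothing=\mathcal X_I$. Lemma 6.1 now gives (1).

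Let $e_s$ be the relative dimension of $\mathcal X_{[s]}\to M_{[s]}$. It vanishes for $s>d$. Attaching the faces of $\Delta^I$ one by one gives $\dim\mathcal X_I=\sum_se_s\binom{\#I}{s}$. Together with Proposition 2.2, this is (2). ∎

Call a morphism of gerbes *connected* if its fibres over all fields are irreducible. Such morphisms are stable under composition. The next lemma is related to the splitting varieties of [DF].

**Lemma 6.2.** *Every gerbe $\mathcal Z$ receives a connected morphism from the spectrum of a field.*

*Proof.* Let $\mathcal Z$ be $n$-truncated with $n\ge1$. By induction and Proposition 2.2, it suffices to find a connected morphism from an $(n-1)$-truncated gerbe.

Choose a point $U=\operatorname{Spec}L\to\mathcal Z$. Over a sufficiently large field, a fibre of $U\to\mathcal Z$ is a coproduct of geometrically irreducible stacks. Let $e$ be their number. Let $W$ be the $e$-th fibre power of $U\times\mathbb A^1$ over $\mathcal Z$. It is $(n-1)$-truncated.

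Consider the points of $[W/\mathfrak S_e]$ whose $e$ coordinates lie in pairwise distinct geometric components of the fibre of $U$. This condition is invariant under field extension. It selects exactly one generic point in each sufficiently large fibre of $[W/\mathfrak S_e]\to\mathcal Z$. Let $\mathcal W\subseteq[W/\mathfrak S_e]$ be the gerbe at the image of that point. Then $\mathcal W\to\mathcal Z$ is connected.

On $\mathcal W$ the $e$ affine coordinates are distinct. Since $\mathfrak S_e$ acts freely on tuples of distinct points of $\mathbb A^1$, the gerbe $\mathcal W$ is $(n-1)$-truncated. ∎

*Proof of Theorem 1.3(3).* Suppose that a system has been built on sets with fewer than $n$ elements, using connected morphisms (1.1). Attaching a face then gives a dense morphism with irreducible fibre over the generic point. So $M_{[n]}$ is irreducible.

Given any connected $\mathcal Y_n\to[M^\circ_{[n]}/\mathfrak S_n]$, let $\mathcal X_{[n]}$ be its base change to $M_{[n]}^\circ$. It is irreducible and is an $\mathfrak S_n$-torsor over a gerbe, so it is a gerbe. Its equivariant map to $M_{[n]}$ extends the system to sets with $n$ elements. Thus arbitrary connected choices give a free system.

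Now let $\mathcal Y_0$ be an $r$-truncated gerbe. For $1\le n\le r$ choose $\mathcal Y_n$ to be the spectrum of a field, by Lemma 6.2. For $n>r$ take the identity in (1.1). By Lemma 6.1 and induction, $M_{[n]}$ is $0$-truncated for $n>r$. Hence $\mathcal X_I$ is the spectrum of a field for all $I\ne\varnothing$. The system is faithful and has width $\le r$, so Theorem 1.2 applies. ∎

## 7. Structure of $\mathrm{Sm}_K(\mathfrak S_\Psi)$

By flat descent, vector bundles and their cohomology are defined on all objects of $\mathcal T$, and they turn colimits into limits. Write $H^*(\mathfrak S_\Psi,V)=\operatorname{Ext}^*(K,V)$. Let $\check C(J,m;V)$ be the alternating complex
$$\prod_{\#T=1}V_{J\sqcup T\times[m]}\to\prod_{\#T=2}V_{J\sqcup T\times[m]}\to\cdots\qquad(T\subset\mathbb N).$$
It computes the derived limit over $T$. Fix $N\geq 1$ such that $\mathcal X_J$ is a scheme for $\#J\ge N$. The next lemma is a form of Cartan's criterion.

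**Lemma 7.1.** *Suppose that $\check C(J,m;V)$ is exact in positive degrees whenever $\#J\ge N$ and $m\ge N$. Then $\check C(\varnothing,N;V)$ computes $H^*(\mathfrak S_\Psi,V)$.*

*Proof.* Let $F(J)$ be the $K$-span of the injections $J\hookrightarrow\Psi$, and put $H_J^q=\operatorname{Ext}^q(F(J),V)$. The objects $\bigoplus_{\#T=p+1}F(J\sqcup T\times[m])$ form a resolution of $F(J)$. Indeed, a cycle involves finitely many elements of $\mathbb N$ and of $\Psi$, so it bounds its cone on a new block. We obtain a spectral sequence
$$E_1^{pq}=\prod_{\#T=p+1}H^q_{J\sqcup T\times[m]}\Longrightarrow H_J^{p+q}.$$

We show by induction on $q\ge1$ that $H_J^q=0$ for $\#J\ge N$. The hypothesis and the vanishing in lower degrees make $H_J^q\to H^q_{J\sqcup[m]}$ injective for all $m\ge N$. But each class dies for large $m$: in an injective resolution of $V$, a representing cocycle is the boundary of an element with open stabilizer.

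The spectral sequence for $J=\varnothing$ and $m=N$ now gives the lemma. ∎

**Proposition 7.2.** *$H^*(\mathfrak S_\Psi,P(I,E))$ equals $H^*(\mathcal X_\varnothing,E)$ if $I=\varnothing$, and vanishes otherwise.*

*Proof.* For $V=P(I,E)$ and $\#J\ge N$ one has
$$V_J=\bigoplus_{f\colon I\hookrightarrow J}\Gamma(\mathcal X_J,f^*E).$$
So for any $J$ and any $m\ge N$, the complex $\check C(J,m;V)$ is a product of complexes indexed by the injections $f\colon I\hookrightarrow J\sqcup\mathbb N\times[m]$. Let $T_0\subset\mathbb N$ be the set of blocks met by $f$.

If $T_0=\varnothing$, the factor computes $H^*(\mathcal X_J,f^*E)$, by Lemma 3.2(3).

If $T_0\ne\varnothing$, the terms of the factor are indexed by the sets $T\supseteq T_0$. Up to shift and signs, it is the augmented Čech complex of $f^*E$ over the affine scheme $\mathcal X_{J\sqcup T_0\times[m]}$. It is exact, again by Lemma 3.2(3).

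Hence Lemma 7.1 applies and gives the result. ∎

*Proof of Theorem 1.4.* The system of $K$ as an $\mathfrak S_{\Psi|J}$-field is the shift $\mathcal X_{J\sqcup-}$.

(1) By shifting we may take $I=\varnothing$. Full faithfulness is Proposition 7.2 in degree $0$, applied to $E'^\vee\otimes E$.

If $V$ is finite-dimensional, enlarge $N$ so that $K\otimes_{K_J}V_J=V$ for $\#J\ge N$. The $V_{T\times[N]}$ are compatible vector bundles. By Lemma 3.2(3) they descend to a bundle $E$ on $\mathcal X_\varnothing$. For $\#J\ge N$, both $V_J$ and the pullback of $E$ restrict to the family $V_{J\sqcup T\times[N]}$. So they are isomorphic, functorially in $J$, and $E_K\cong V$.

(2) By Frobenius reciprocity, the left side is $H^q(\mathfrak S_{\Psi|J},(E'_K)^\vee\otimes P(I,E))$. Decompose the coefficients according to the finitely many $\mathfrak S_{\Psi|J}$-orbits of injections $f\colon I\hookrightarrow\Psi$. Each summand has the form $P(I',E'')$ for the shifted system, with $I'=f(I)\smallsetminus J$. By Proposition 7.2, only the $f$ with image in $J$ contribute, and they give the stated terms.

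(3) We use two results of Rovinsky. First, $\mathrm{Sm}_K(\mathfrak S_\Psi)$ is locally noetherian [R1, Theorem 3.18]. Second [R3, §5.2], for finitely generated $V\ne0$ there are a finite $J$ and an $\mathfrak S_{\Psi|J}$-isomorphism
$$V\cong\bigoplus_{s\le n}K\Bigl\langle\tbinom{\Psi\smallsetminus J}{s}\Bigr\rangle^{r_s},\qquad r_n\ne0,\tag{7.1}$$
where the $s$-th summand is built from the $K$-span of the $s$-element subsets. The *level* $n$ is the degree of the eventually polynomial function $\#S\mapsto\dim_{K_S}V_S$, and this polynomial is additive in exact sequences.

We use induction on $n$. For $\#I=n$ put
$$Q^I=V\Big/\sum_{S\not\supseteq I}K\cdot V_S.$$
Every vector has finite support, so there is an equivariant map $\varphi\colon V\to Q=\bigoplus_IQ^I$.

If $I\cap J=\varnothing$, then (7.1) identifies $V\to Q^I$ with the map to $K^{r_n}$ that takes the coefficients of $[I]$. In particular, $Q^I$ is finite-dimensional, so $Q^I=E_K$ for a bundle $E$ on $\mathcal X_I$ by (1). Averaging over $\mathfrak S_I$ shows that $Q$ is a direct summand of $P(I,E)$.

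The same identification shows that $\ker\varphi$ lies in the summands of (7.1) with $s<n$. It also shows that $\operatorname{coker}\varphi$ is a quotient of $\bigoplus_{I\cap J\ne\varnothing}Q^I$. Both are therefore zero or finitely generated of level $<n$. This completes the induction. ∎

## 8. Some examples

Let $Z$ be a system of irreducible stacks with dense matching maps. Then the gerbes $Z_I^\circ$ form a free system. Indeed, its matching object maps to that of $Z$ by a smooth monomorphism, and its matching map is the corresponding base change of the dense map $Z_I^\circ\to Z(\partial\Delta^I)$.

**Example 8.1 (Fields of invariants).** Let an algebraic group $H$ act faithfully on a smooth geometrically irreducible variety $Y$. The stacks $Z_I=[Y^I/H]$ give a faithful free system of width $\le1$, with field $k(Y^\Psi)^H$ and $\mathcal X_\varnothing=BH$.

For the field of cross-ratios, the first three gerbes are the classifying stacks of $\mathrm{PGL}_2$, of its Borel subgroup and of $\mathbb G_{\mathrm m}$. Their dimensions $-3,-2,-1$ are the values of $p(n)=n-3$ at $n=0,1,2$. The objects $\mathcal J_m$ of [R3] are the $P(\{x\},E)$ attached to the characters of the Borel subgroup.

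**Example 8.2 (Generic cocycles).** Let $A$ be a connected commutative algebraic group and $n\ge1$. Let $Z_I$ be the sheaf of spaces attached to the augmented alternating cochain complex
$$A\to C^0(\Delta^I,A)\to\dots\to C^{n-1}(\Delta^I,A),$$
placed in homological degrees $n,\dots,0$. Then $Z_\varnothing=B^nA$. For $I\neq\varnothing$, $Z_I$ is the group $A^{\binom{\#I-1}{n}}$ of $n$-cocycles.

The matching map is a torsor under $B^{n-\#I}A$ if $\#I\le n$, and an equivalence otherwise. So the function field $K$ of the generic $n$-cocycle has $\pi_n=A$, and its other higher Galois groups are trivial.

Take $A=\mathbb G_{\mathrm a}$. Then $B^nA$ is presented by a simplicial vector group. Its ring of functions is the symmetric algebra of a cosimplicial vector space with cohomology $k$ in degree $n$. Hence $H^*(\mathfrak S_\Psi,K)$ is free graded-commutative on one generator of degree $n$. For $n=2$ this is the example of §1.3.

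**Example 8.3 (Finite covers).** In $k(x_u,\sqrt{x_u+x_v}\mid u\ne v)$ the displayed generators form a free family. The system therefore consists of spectra of fields, and $\mathcal X_{[2]}\to M_{[2]}^\circ$ is a double cover. So the morphisms (1.1) need not be connected.

## References

[Al] D. Aldous, *Representations for partially exchangeable arrays of random variables*, J. Multivariate Anal. **11** (1981).

[BDES] A. Bik, J. Draisma, R. Eggermont, A. Snowden, *The geometry of polynomial representations*, IMRN (2023), arXiv:2105.12621.

[BLR] S. Bosch, W. Lütkebohmert, M. Raynaud, *Néron models*, Springer, 1990.

[DEF] J. Draisma, R. Eggermont, A. Farooq, *Components of symmetric wide-matrix varieties*, arXiv:2103.05415.

[DF] C. Demarche, M. Florence, *Splitting families in Galois cohomology*, Ann. Sci. Éc. Norm. Supér. **53** (2020).

[GKK] J. Goodrick, B. Kim, A. Kolesnikov, *Type-amalgamation properties and polygroupoids in stable theories*, arXiv:1404.1525.

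[Hr] E. Hrushovski, *Groupoids, imaginaries and internal covers*, arXiv:math/0603413.

[Ka] M. Kamensky, *Higher internal covers*, arXiv:2210.02699.

[L1] J. Lurie, *Higher topos theory*, Princeton University Press, 2009.

[L2] J. Lurie, *Spectral algebraic geometry*, 2018.

[NS] R. Nagpal, A. Snowden, *The semi-linear representation theory of the infinite symmetric group*, Represent. Theory **28** (2024), 533–551.

[Pr] J. P. Pridham, *Presenting higher stacks as simplicial schemes*, arXiv:0905.4044.

[R1] M. Rovinsky, *Semilinear representations of symmetric groups and of automorphism groups of universal domains*, Selecta Math. **24** (2018), 2319–2349.

[R2] M. Rovinsky, *Lüroth's theorem for fields of rational functions in infinitely many permuted variables*, Sbornik Math. **216** (2025), arXiv:2408.04028.

[R3] M. Rovinsky, *Partial fraction decompositions, and semilinear representations of infinite symmetric groups*, arXiv:2205.15144.

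[Si] C. Simpson, *Algebraic (geometric) $n$-stacks*, arXiv:alg-geom/9609014.

[SS] S. Sam, A. Snowden, *GL-equivariant modules over polynomial rings in infinitely many variables*, Trans. Amer. Math. Soc. **368** (2016).

[Sw] M. Sweedler, *The predual theorem to the Jacobson–Bourbaki theorem*, Trans. Amer. Math. Soc. **213** (1975).

[TV] B. Toën, G. Vezzosi, *Homotopical algebraic geometry II: geometric stacks and applications*, Mem. Amer. Math. Soc. **193** (2008).
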